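# The p-adic Corlette–Simpson theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a smooth projective variety over $\overline{\mathbb Q}_p$. We prove that the $p$-adic Simpson correspondence identifies continuous $\mathbb C_p$-representations of $\pi_1(X)$ with semistable Higgs bundles whose rational Chern classes vanish. For curves this answers a question of Faltings. We also prove that every numerically flat vector bundle has trivial reduction on a model of a finite étale cover. It therefore carries étale parallel transport, as Deninger and Werner hoped.

## 1. Introduction

Write $C=\mathbb C_p$, with ring of integers $\mathfrak o$, maximal ideal $\mathfrak m$ and valuation $v(p)=1$. Let $X$ be a smooth proper connected variety over $\overline{\mathbb Q}_p$. A *v-bundle* is a vector bundle on the v-site, or equivalently the pro-étale site, of $X_C$. Descent from the universal pro-finite-étale cover $\widetilde X$ embeds continuous finite-dimensional $C$-representations of $\pi_1(X)$ fully faithfully into v-bundles [He1, Thm. 5.2]. We say that a v-bundle *is a representation* if it lies in the essential image.

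The $p$-adic Simpson correspondence is an exact tensor equivalence
$$\mathbf S:\{\text{Higgs bundles on }X_C\}\longrightarrow\{\text{v-bundles}\},$$
due to Faltings [Fa] for curves and to Heuer [He3] in general. It depends on an exponential for $C$ and on a first-order lift of $X_C$ to $B_{\rm dR}^+$, and it is natural for morphisms of lifted varieties. Varieties over $\overline{\mathbb Q}_p$ have canonical functorial lifts.

The main remaining problem is to decide which Higgs bundles give representations [He3, Question 1.3]. Faltings asked whether, on a curve, all semistable Higgs bundles of degree zero do. Deninger and Werner asked whether every semistable vector bundle of degree zero on a curve has potentially strongly semistable reduction [DW1]. In any dimension, they asked for a condition not involving models that guarantees parallel transport, and they suggested numerical flatness [DW2, §§1, 10].

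### Previous results

- Bundles with numerically flat *reduction* give representations [DW1, DW2, Wü, MaW]. On curves, Xu characterized the Higgs bundles of representations by a reduction condition [Xu]. Such conditions have been verified in special cases, for example in [HW].
- The problem is solved in rank one [He2] and on abeloid varieties [HMW].
- On curves, representations are semistable of degree zero and form an open locus [Fa, Xu, HX].
- Xu and Zhu treated rank-two Higgs bundles with nonzero nilpotent Higgs field on curves, for a lift chosen according to the bundle [XZ].

A negative answer to Faltings' question was announced in the 2024 preprint [An]; see [He3, §1.1]. That claim is incompatible with Theorem A below. The later paper [XZ] describes the question as widely open, even for zero Higgs field.

### New results

**Theorem A.** *Let $X$ be a smooth polarized projective variety over $\overline{\mathbb Q}_p$. For every lift and exponential, the $p$-adic Simpson correspondence gives an equivalence between*

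- *continuous finite-dimensional $C$-representations of $\pi_1(X)$, and*
- *slope semistable Higgs bundles on $X_C$ with vanishing rational Chern classes.*

**Theorem B.** *Let $X$ be smooth and proper over $\overline{\mathbb Q}_p$. For a vector bundle $E$ on $X_C$ the following are equivalent.*

1. *$E$ is numerically flat.*
2. *The v-bundle associated with $E$ is a representation.*
3. *There are a finite étale cover $X'\to X$ and a proper flat model $\mathcal X'$ over $\overline{\mathbb Z}_p$ such that $E|_{X'}$ extends to a vector bundle on $\mathcal X'_{\mathfrak o}$ that is trivial modulo $p$.*

*Hence the category $\mathcal B^\sharp(X_C)$ on which [DW2, §10] constructs parallel transport consists exactly of the numerically flat bundles.*

Both follow from an intrinsic statement, whose terms are defined in §2.

**Theorem C.** *Let $X$ be smooth and proper over $\overline{\mathbb Q}_p$. A v-bundle is a representation if and only if its rational Chern classes vanish and its pullback to every smooth projective curve over $\overline{\mathbb Q}_p$ is semistable.*

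We do not treat varieties that are not defined over $\overline{\mathbb Q}_p$. Over fields larger than $\mathbb C_p$ the statement can fail already in rank one [He2].

### Method

After an alteration and an approximation, a v-bundle comes from a prismatic crystal on a semistable model. Frobenius pullback changes the crystal but not the v-bundle. We alternate Frobenius pullback with Langton's semistable reduction [Lt].

The key estimate, Proposition 5.1, says that the $n$-th modification has size $O(p^{-n})$, uniformly in the field of definition. Over a finite ring there are only finitely many semistable crystals, so the sequence repeats to high precision. The repetition gives an approximate Frobenius structure on a lattice, and its fixed points form an étale local system.

The iteration is modelled on the Higgs–de Rham flow of Lan–Sheng–Zuo [LSZ] and Langer [La2]. The pigeonhole argument goes back to [LS] and is used in [DW2]. The link between Frobenius descent, $q$-connections and generalized representations is in the spirit of [MT].

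## 2. Preliminaries on v-bundles

We write $\mathcal O,\mathcal O^+,\mathcal O^{\flat+}$ for the structure sheaves on the v-site, and $\nu^*E=\mathbf S(E,0)$ for the v-bundle of a vector bundle $E$. The rank is always $r$.

A *lattice* in $V$ is a locally free $\mathcal O^+$-submodule $L$ with $L[1/p]=V$. A finitely generated submodule that spans $V$ is a lattice. Indeed, on the rational subset where $r$ given generators have the largest determinant, they form a basis by Cramer's rule.

### Chern classes and semistability

Fix a prime $\ell\ne p$. The projective bundle $\mathbb P(V)$ is v-locally trivial, so by base change [Sc2, §§16–17] it satisfies the projective bundle formula. Grothendieck's construction gives classes $c_i(V)\in H^{2i}(X_C,\mathbb Z_\ell(i))$. They commute with pullback and are the usual classes for $\nu^*E$. We need two properties.

**(C1)** They are constant in a family over a connected rigid space, since the cohomology of the fibres is a constant sheaf on the base.

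**(C2)** Let $\mathcal X$ be a proper flat model. Suppose that $V$ has a lattice $L$ such that $L/p$ is pulled back from a vector bundle $\mathcal E$ on $\mathcal X_{\mathfrak o/p}$. Then $c_i(V)$ is the image of $c_i(\mathcal E)$ under $H^*(\mathcal X_{\overline{\mathbb F}_p})\to H^*(X_C)$.

To see (C2), note that a line in $V$ determines a line in $L$, and hence in $L/p$. This gives a morphism of sites $\mathbb P(V)_v\to\mathbb P(\mathcal E)_{\text{ét}}$. It respects $c_1(\mathcal O(1))$ because $1+p\mathcal O^+$ is uniquely $\ell$-divisible.

Heuer's functor has the form $\mathbf S(E,\theta)=\nu^*E\otimes_{\mathcal B}\mathcal L$. Here $\mathcal B$ is the spectral algebra, and $\mathcal L$ lies in the identity component of the rigid Picard group of invertible $\mathcal B$-modules [He3, §1.4]. By (C1), $\mathbf S$ preserves Chern classes.

On a curve, $\deg V=c_1(V)$ is therefore an integer. We call $V$ *semistable* if no v-subbundle has larger slope. Under $\mathbf S$ this is semistability of Higgs bundles.

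### Recognizing representations

Call a lattice $L$ *good* if, for some $t\in\mathfrak m$ dividing $p$, the module $L/t$ becomes free on a finite étale cover of $X$. The first lemma is standard; compare [Wü].

**Lemma 2.1.** *A v-bundle with a good lattice is a representation.*

*Proof.* For each finite étale cover $X'$, the group $H^i(X'_C,\mathcal O^+/t)$ is almost isomorphic to $H^i(X'_C,\mathbb F_p)\otimes\mathfrak o/t$ [Sc1, Thm. 5.1]. In the limit, $H^0(\widetilde X,\mathcal O^+/t)$ is almost $\mathfrak o/t$, and $H^1(\widetilde X,\mathcal O^+/t)$ is almost zero. In particular $H^0(\widetilde X,\mathcal O)=C$.

Let $(e_i)$ be a basis of $L/t$ on $\widetilde X$. Lift it through the $L/t^j$, multiplying at each step by an element of $\mathfrak m$ to kill the obstruction. Choose these elements with total valuation less than $v(t)$. We obtain sections of $L$ congruent to $ae_i$ modulo $t$, with $v(a)<v(t)$. They form a basis of $aL$. So $V$ is trivial on $\widetilde X$, and its descent datum is a continuous homomorphism $\pi_1(X)\to\mathrm{GL}_r(C)$. ∎

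**Lemma 2.2.** *Let $Q>1$ be a power of $p$, let $c\ge1$ and $N=3c+1$, and let $t\in\mathfrak m$ satisfy $t^{QN}\mid p$. Let $\Phi:\mathcal O^+/t^N\to\mathcal O^+/t^{QN}$ be the $Q$-th power map. Suppose that $L_1,L$ are lattices with*
$$t^{Qc}L\subset L_1\subset L,\qquad \Phi^*(L/t^N)\cong L_1/t^{QN}.$$
*Then there is a good lattice $L'$ with $t^{2c}L\subset L'\subset L$.*

*Proof.* Let $\beta:L/t^{QN}\to L_1/t^{QN}\cong\Phi^*(L/t^N)$ be induced by multiplication by $t^{Qc}$. Consider the sheaf of solutions $x\in L/t^{QN}$ of $\Phi^*x=\beta(x)$. Let $\mathbb L$ be its image in $L/t^{2c+1}$.

Work locally with a basis of $L$. Identify $\mathcal O^+/t^{QN}$ with a quotient of $\mathcal O^{\flat+}$, and write $t$ also for a tilt of $t$. Lift $\beta$ to a matrix $B$ over $\mathcal O^{\flat+}$. The inclusion $L_1\subset L$ gives a matrix $A$ with $AB\equiv t^{Qc}$ modulo $t^{QN}$. Hence $t^{Qc}B^{-1}$ is integral.

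By Lang's theorem there is, étale locally, an invertible matrix $Y$ over $\mathcal O^\flat$ with $Y^{(Q)}=BY$. Here $(Q)$ denotes the entrywise $Q$-th power. Taking norms in this equation and in $(Y^{-1})^{(Q)}=Y^{-1}B^{-1}$ shows that $Y$ and $t^{2c}Y^{-1}$ are integral.

If $Ya$ lifts a solution, then $a^{(Q)}-a$ is divisible by $t^{Q(N-2c)}$. So locally $a$ is congruent to an element of $\mathbb F_Q^r$ modulo $t^{2c+1}$. Thus locally $\mathbb L=Y\mathbb F_Q^r$, and $\mathbb L$ is an $\mathbb F_Q$-local system of rank $r$. It is trivialized by a finite étale cover.

Let $L'\subset L$ be the preimage of the $\mathcal O^+$-span of $\mathbb L$. Locally, lifts of the columns of $Y$ form a basis of $L'$. Hence $t^{2c}L\subset L'$ and $L'/t\cong\mathbb L\otimes_{\mathbb F_Q}\mathcal O^+/t$. ∎

## 3. Crystals on a semistable model

Let $K/\mathbb Q_p$ be finite, with uniformizer $\pi$ and residue field $k$. In §§3–6, $\mathcal X$ is a projective strictly semistable $\mathcal O_K$-scheme of relative dimension $d\ge1$, with geometric generic fibre $X$. Fix a very ample $\mathcal O(1)$, and assume that the $s$ components of $\mathcal X_k$ are geometrically irreducible. Write $\Omega$ and $\mathcal T$ for the logarithmic cotangent and tangent bundles.

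A *constant* means a positive integer depending only on these data and on $r$.

### Charts

Put $\mathfrak S=W(k)[[u]]$, with Frobenius lift $\varphi(u)=u^p$. Let $\xi\in\mathfrak S$ be the Eisenstein polynomial of $\pi$, of degree $e$.

A *chart* is an affine formal open $U=\operatorname{Spf}R$ of $\mathcal X$ with an étale map to $\{x_0\cdots x_d=\pi\}$, such that each $\{x_i=0\}$ is irreducible or empty. The ring $R$ lifts uniquely to a $(p,u)$-completely étale algebra $A$ over $\mathfrak S[x_0,\dots,x_d]/(x_0\cdots x_d-u)$. The rule $\varphi(x_i)=x_i^p$ extends uniquely to $A$. Let $\partial_1,\dots,\partial_d$ be dual to $d\log x_1,\dots,d\log x_d$.

Cover $\mathcal X$ by charts $U_\alpha$. Let $A_{\alpha\beta}$ and $A_{\alpha\beta\delta}$ be the coproducts of the $A_\alpha$ in the log prismatic site of $\mathcal X/\mathfrak S$ [Ko]. They have the following explicit form. On $U_{\alpha\beta}$, after renumbering, the two coordinate systems satisfy $x_i'=v_ix_i$ with units $v_i$. Restrict $A_\alpha$ to the overlap, and lift the $v_i$ to units $\tilde v_i$ with product $1$, taking $\tilde v_i=1$ if $\alpha=\beta$. Then $A_{\alpha\beta}$ is the prismatic envelope
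$$A_\alpha[z_1^{\pm1},\dots,z_d^{\pm1}]\Big\{\frac{z_i/\tilde v_i-1}{\xi}\Big\}^\wedge,\qquad\varphi(z_i)=z_i^p .$$
It receives $A_\beta$ through $x_i'\mapsto z_ix_i$, where $z_0=(z_1\cdots z_d)^{-1}$.

We use the following standard facts; see [BS, Prop. 3.13], [BL, Prop. 5.12] and [MiW, §3].

**(P1)** The coproducts are $(p,u)$-completely faithfully flat over each factor, restricted to the overlap. All structure maps commute with $\varphi$.

**(P2)** Put $w=(z-1)/\xi$ and $D=\mathfrak S[z^{\pm1}]\{w\}^\wedge$. Then $G=\operatorname{Spf}D$ is a group under multiplication of $z$, and $A_{\alpha\alpha}$ describes the action $x_i\mapsto z_ix_i$ of $G^d$. Modulo $\xi$ this action is trivial. The ring $D/\xi$ is the completed divided power algebra over $\mathcal O_K$ on the additive coordinate $w$.

**(P3)** Put
$$w_{\alpha\beta}=\sum_{i=1}^d\frac{z_i/\tilde v_i-1}{\xi}\,\partial_i'\ \in\ \mathcal T\otimes A_{\alpha\beta}/\xi .$$
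The $\tilde v_i$ identify the two logarithmic lifts modulo $\xi^2$, and $\xi w_{\alpha\beta}$ is the difference of the two resulting maps to $A_{\alpha\beta}/\xi^2$. Hence
$$w_{\alpha\beta}+w_{\beta\delta}-w_{\alpha\delta}=o_{\alpha\beta\delta}\in\mathcal T(U_{\alpha\beta\delta}),$$
the cocycle obstructing a global lift. Moreover $\operatorname{Spf}(A_{\alpha\beta}/\xi)\to U_{\alpha\beta}$ is a torsor under the groups of both charts. These translate $w_{\alpha\beta}$ by $-\sum w_i\partial_i$ and by $\sum w_i\partial_i'$. So the torsor identifies the two groups through the change of basis in $\mathcal T$.

### Crystals

Let $\Lambda$ be a complete $\mathfrak S$-algebra. A *crystal over $\Lambda$* is a family of finitely presented $A_\alpha\widehat\otimes\Lambda$-modules with descent isomorphisms over the $A_{\alpha\beta}\widehat\otimes\Lambda$ satisfying the cocycle condition. On one chart it is a $G^d$-equivariant module. By flat descent the notion is local and independent of the charts.

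Choose compatible roots $\pi_n=\pi^{1/p^n}$ and primitive $p^n$-th roots of unity $\zeta_n$. Map $\mathfrak S$ to $W(\mathfrak o^\flat)$ by $u\mapsto[\pi^\flat]$. Let $\iota_n:W(\mathcal O^{\flat+})\to\mathcal O^+$ be $\varphi^{-n}$ followed by Fontaine's map.

A crystal *of level $n$* is a crystal over the ring of integers $\Lambda$ of a finite extension of $K(\pi_n)$ in $C$, viewed as an $\mathfrak S$-algebra through $\iota_n$. Thus $u=\pi_n$ in $\Lambda$. We write $\varpi$ for a uniformizer of $\Lambda$, write $\kappa$ for its finite residue field, and put
$$R_n=A\widehat\otimes_{\iota_n}\Lambda,\qquad Y=\mathcal X_k\otimes_{\iota_n}\kappa,\qquad \bar M=M/\varpi,\qquad M_{\mathfrak o}=M\widehat\otimes_\Lambda\mathfrak o .$$
The rings $R_n$ are noetherian and normal. By (P1), crystals of level $n$ over $\Lambda$ form an abelian category, with kernels, cokernels and duals computed on charts.

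Let $B$ be a crystal killed by $\varpi$. By (P2), its structure on a chart is given by commuting nilpotent linear operators $\theta_i$, the $i$-th coaction being $\sum_j\theta_i^j\,w^{[j]}$. By (P3), these define a morphism of crystals
$$\theta=\sum\theta_i\,d\log x_i:B\to B\otimes\Omega .$$
The crystals with $\theta=0$ are exactly the coherent sheaves on $Y$.

If $\pi_{n+1}\in\Lambda$, then $\varphi$ induces a $\Lambda$-linear map $\phi:R_n\to R_{n+1}$, which adjoins $p$-th roots of the coordinates. So $\phi^*$ takes crystals of level $n$ to crystals of level $n+1$. On coherent sheaves on $Y$ it is pullback by relative Frobenius. We extend $\Lambda$ as needed when applying $\phi^*$.

### Realization

For a chart $U$, let $U_\infty\to U_C$ be the affinoid perfectoid cover obtained by adjoining all $x_i^{1/p^m}$, with $\prod_i x_i^{1/p^m}=\pi_m$ [ČK, §3]. Write $R_\infty=\mathcal O^+(U_\infty)$. The Galois group $\mathbb Z_p^d$ has generators $\gamma_1,\dots,\gamma_d$.

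There is a Frobenius-equivariant map $A\to W(R_\infty^\flat)$ with $x_i\mapsto[x_i^\flat]$. Two choices of charts and roots are joined by the map from $A_{\alpha\beta}$ with $z_i\mapsto[x_i'^\flat/x_i^\flat]$. Composing with $\iota_n$, a crystal $M$ of level $n$ defines a finitely presented $\mathcal O^+$-module $\mathcal F(M)$ on the v-site of $X_C$. The same construction applies to crystals over $\mathfrak o$. It has two immediate properties.

**(F1)** $\mathcal F(\phi^*M)=\mathcal F(M)$, because $\iota_{n+1}\varphi=\iota_n$.

**(F2)** Suppose $\pi_n^N\mid p$. Then $\iota_n$ identifies $\mathcal O^{\flat+}/u^N$ with $\mathcal O^+/\pi_n^N$, and identifies $\Lambda/u^N$ with an $\mathfrak S$-subalgebra of $\mathfrak o^\flat/u^N$. As an $\mathcal O^{\flat+}/u^N$-module, $\mathcal F(M)/\pi_n^N$ depends only on this subalgebra and on the crystal $M/u^N$ over it. It does not depend on $n$.

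A *flat crystal of rank $r$* is a $\Lambda$-flat crystal $M$ with $M[1/p]$ locally free of rank $r$. It gives a v-bundle and a lattice
$$V(M)=\mathcal F(M)[1/p],\qquad L(M)=\mathcal F(M)/\text{torsion}.$$
A *modification* of $M$ is a flat crystal with the same $M[1/p]$.

The element $\gamma_i$ is the point $z=[(1,\zeta_1,\zeta_2,\dots)]$ of the $i$-th factor of $G^d$. So it acts on $M_{\mathfrak o}$ over a chart.

**Lemma 3.1.** *For a flat crystal $M$ of level $n$, the operator*
$$\Theta_i=\frac{\gamma_i-1}{\zeta_{n+1}-1}$$
*preserves $M_{\mathfrak o}$. Modulo $\varpi$ it equals $\sum_{j\ge1}a_j\theta_i^j$, with $a_j\in\mathfrak o/\varpi$ and $a_1$ a unit.*

*Proof.* Put $\mu=[(\zeta_1,\zeta_2,\dots)]-1$. The point $\gamma:D\to W(\mathfrak o^\flat)$ sends $w$ to $\varphi(\mu)/\xi$, a unit multiple of $\mu$. The ideal $(\mu)$ is stable under the $\delta$-structure, and $w$ generates $D$ topologically as a $\delta$-algebra. So $\gamma$ is congruent to the counit modulo $\mu$.

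Their difference divided by $\mu$ is an $\mathfrak S$-linear functional on $D$, sending $1$ to $0$ and $w$ to a unit. Apply it to the coaction, and use $\iota_n(\mu)=\zeta_{n+1}-1$. ∎

## 4. Semistable crystals

Call a closed subset of $Y$ *negligible* if it has codimension at least two. Let $Z$ be the curve cut out on $Y$ by $d-1$ generic hyperplanes, over a purely transcendental extension of $\kappa$. Restriction to $Z$ is exact. If $d=1$, then $Z=Y$ and negligible sets are empty.

A crystal $B$ killed by $\varpi$ is filtered by the kernels of the powers of $\theta$. The associated graded $\operatorname{gr}B$ is a coherent sheaf, whose class in $G_0(Y)$ is additive in $B$. So $B$ has a Hilbert polynomial and an Euler characteristic $\chi_Z(B)=\chi(Z,\operatorname{gr}B|_Z)$.

Fix one component of $Y$, let $\operatorname{rk}$ be the rank on it, and put
$$\deg B=\chi_Z(B)-\operatorname{rk}(B)\,\chi(\mathcal O_Z)\in\mathbb Z .$$
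This extends additively to crystals killed by a power of $\varpi$. If $B$ has nowhere dense support, then $\deg B\ge0$, with equality exactly when the support is negligible.

Suppose that $B$ is pure of dimension $d$, with the same rank $r'$ on all components. At the generic points, $\bigwedge^{r'}B$ has rank one, so $\theta=0$ on it and it is a sheaf. Let $\sigma$ be a generator there. At a codimension-one point $\mathfrak p$, choose a generic basis $b_1,\dots,b_{r'}\in B_{\mathfrak p}$ and write $\sigma=f\,b_1\wedge\dots\wedge b_{r'}$. Put
$$\operatorname{ord}_{\mathfrak p}\sigma=\operatorname{ord}_{\mathfrak p}f+\operatorname{length}B_{\mathfrak p}/(b_1,\dots,b_{r'}).$$

**Lemma 4.1.** *This number is independent of the choices, and $\deg B=\sum_{\mathfrak p}\operatorname{ord}_{\mathfrak p}(\sigma)\deg\mathfrak p$.*

*Proof.* A change of generic basis changes the length by the order of its determinant [Fu, Lemma A.2.6]. Split the kernel filtration at the generic points. Then $B_{\mathfrak p}$ and $(\operatorname{gr}B)_{\mathfrak p}$ become commensurable modules with the same graded pieces, so their relative index is zero. We may therefore replace $B$ by the sheaf $\operatorname{gr}B$. For a sheaf, choose a generic isomorphism with $\mathcal O^{r'}$ of determinant $\sigma$, and compare Euler characteristics on $Z$. ∎

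A flat crystal $M$ of rank $r$ is *balanced* if $\bar M$ has Hilbert polynomial $r\chi(\mathcal O_Y(m))$. Then $\deg\bar M=0$. This property is invariant under modification: if $M'\subset M$ has torsion quotient $T$, then
$$[\bar M]-[\bar M']=[T/\varpi]-[T[\varpi]]=0 .$$

We call $M$ *semistable* if it is balanced and reflexive, and every subcrystal of $\bar M$ has degree at most $0$. Reflexivity implies that $\bar M$ is pure. Semistability is preserved by extending $\Lambda$, since a subcrystal over the larger residue field can be viewed as a subcrystal of a sum of copies of $\bar M$.

**Lemma 4.2.**

1. *There are constants $m_0,N_0$ such that $\operatorname{gr}\bar M$ is a quotient of $\mathcal O_Y(-m_0)^{N_0}$ for every semistable $M$ of rank $r$, of any level and over any $\Lambda$.*
2. *Let $\bar\Lambda$ be a fixed finite $\mathfrak S$-algebra of the form $\Lambda/\varpi^j$. The groups $\operatorname{Ext}^1$ between crystals over $\bar\Lambda$ are finite. Up to isomorphism, only finitely many crystals over $\bar\Lambda$ are reductions of semistable crystals of rank $r$.*

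*Proof.* (1) By purity, $\theta^r=0$ on $\bar M$. The $j$-th graded piece embeds in $(\ker\theta)\otimes\Omega^{\otimes j}$. Every subsheaf of $\ker\theta$ is a subcrystal, so it has $\chi_Z\le r|\chi(\mathcal O_Z)|$. Thus $\operatorname{gr}\bar M$ is pure, with fixed Hilbert polynomial and bounded maximal slope. Such sheaves form a bounded family by Langer's theorem [La1, §4]. Only finitely many Frobenius twists of $\mathcal X_k$ occur.

(2) By dévissage it suffices to consider extensions of a sheaf $B$ by a sheaf $B'$. Multiplication by $\varpi$ defines a homomorphism from the extension group to $\operatorname{Hom}(B,B')$. On its kernel, $\theta$ defines a homomorphism to $\operatorname{Hom}(B,B'\otimes\Omega)$. The remaining kernel is $\operatorname{Ext}^1_Y(B,B')$. All three groups are finite.

By (1), only finitely many sheaves $\operatorname{gr}\bar M$ occur over the finite field $\kappa$. The reductions in question are successive extensions of at most $rj$ of their summands. ∎

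Let $0\ne a\in\varpi\Lambda$. We say that $M$ is *destabilized modulo $a$* if $M/a$ has a subcrystal $S$ of positive degree that is flat over $\Lambda/a$ outside a negligible set. Where $S$ is flat, so is $(M/a)/S$, because $\Lambda/a$ is self-injective.

The next lemma is Langton's theorem with a bound.

**Lemma 4.3.** *Let $M$ be balanced and reflexive. Suppose that all subcrystals of $\bar M$ have degree at most $b\ge1$, and that $M$ is not destabilized modulo $a$. Then $M$ has a semistable modification $M'$ with*
$$M\subset M'\subset a^{-b^2(rs+1)}M .$$

*Proof.* Write $(a)=(\varpi^h)$ and $J=b^2(rs+1)h$. We first show that every coherent subcrystal $T\subset M[1/p]/M$ has $\deg T\le J$.

Multiplication by powers of $\varpi$ identifies the crystals $B_j=T[\varpi^j]/T[\varpi^{j-1}]$ with a decreasing chain in $\bar M$. If $\deg T>J$, then more than $b(rs+1)h$ of them have positive degree. Along the chain, the tuple of ranks on the components takes at most $rs+1$ values. Two members with the same ranks and the same degree agree outside a negligible set.

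Hence, for some $j$, the crystals $B_{j+1},\dots,B_{j+h}$ have positive degree and agree outside a negligible set. Put
$$S=\varpi^j\,T[\varpi^{j+h}]\ \subset\ a^{-1}M/M\cong M/a .$$
Outside that set, $\varpi^{h-1}S=S[\varpi]$, so $S$ is flat. Also $\deg S=h\deg B_{j+1}>0$. This contradicts the hypothesis.

Now start with $M_0=M$. If $\varpi^{-1}M_i/M_i$ has a subcrystal of positive degree, let $M_{i+1}$ be its preimage. Then $\deg(M_i/M)\ge i$, so the process stops with $i\le J$.

At that point, the sections of $\bar M_i$ with nowhere dense support form a subcrystal of degree at most $0$. So their support is negligible, and $M_i$ is reflexive outside a negligible set. Its reflexive hull is the required $M'$. ∎

**Lemma 4.4.** *Let $M$ be reflexive of rank $r$, and let $S\subset M/a$ be a subcrystal that is flat outside a negligible set. If $u^r\notin(a)$, then $S/\varpi$ has the same rank on all components of $Y$.*

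*Proof.* Since $Y$ is connected, it suffices to work at a generic point of the intersection of two components. Modulo $a$, the completed local ring is $\Lambda'[[x,y]]/(xy-u)$. Here $\Lambda'$ is local and flat over $\Lambda/a$, with maximal ideal $(\varpi)$. Let $r_1,r_2\le r$ be the ranks on the branches $x\neq0$ and $y\neq0$.

Put $t=x+y$. By flatness and purity, the completion $\widehat S$ is finite free over $\Lambda'[[t]]$. Over $\Lambda'((t))$, the polynomial $T^2-tT+u$ has roots
$$t_+\in t\,(1+t^{-1}\Lambda'[t^{-1}])\qquad\text{and}\qquad u/t_+ .$$
So $\widehat S[1/t]$ splits into free summands of ranks $r_1$ and $r_2$, on which $y$ acts as $u/t_+$ and $t_+$. Therefore
$$\det(y\mid\widehat S)=u^{r_1}t_+^{\,r_2-r_1}\in\Lambda'[[t]].$$
The coefficient of $t^{r_2-r_1}$ is $u^{r_1}\ne0$. Hence $r_2\ge r_1$, and symmetry gives equality. ∎

## 5. The uniform bound for Frobenius pullback

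A morphism is an *$a$-isogeny* if there is a morphism in the opposite direction with both composites equal to $a$. This property survives any base change. A morphism whose kernel and cokernel are killed by $a$ is an $a^2$-isogeny.

**Proposition 5.1.** *There is a constant $c$, independent of $n$ and $\Lambda$, with the following property. Let $M$ be semistable of level $n$ over $\Lambda\ni\pi_{n+1}$, and suppose that $M'=(\phi^*M)^{**}$ is balanced. Then there is a $\pi_{n+1}^c$-isogeny from $\phi^*M$ to a semistable crystal of level $n+1$ over $\Lambda$.*

*Proof.* Write $u=\pi_{n+1}$ and $\zeta=\zeta_{n+1}$. We compare $\phi^*M$ with $M'$, and then verify the hypotheses of Lemma 4.3 for $M'$ with $a=u^{e+r+1}$.

**Step 1: the grading.** On a chart, give the monomial $x^\mu$ the weight $(\mu_i-\mu_0)_{i=1}^d\in(\mathbb Z/p)^d$. This grades $R_{n+1}$, with weight-zero part $R_n$. It also grades $\phi^*M$ and $M'$. Both have weight-zero part $M$. For $M'$, this holds because $M$ is reflexive and is free at primes of height one.

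Every weight contains a monomial dividing $u^{p-1}$. So multiplication by $u^{p-1}$ on any weight space factors through weight zero. The kernel and cokernel of $\phi^*M\to M'$ are therefore killed by $u^{p-1}$.

Locally on the smooth locus of $Y$, every weight contains an invertible monomial. There $\phi$ is faithfully flat, $M'=\phi^*M$, and a graded module is the pullback of its weight-zero part.

**Step 2: a bound for degrees.** By Lemma 4.2(1), every quotient of $\phi^*\bar M$ has a filtration whose associated graded is a quotient of $\mathcal O(-pm_0)^{N_0}$. So it has
$$\chi_Z\ge-N_0\,h^1(Z,\mathcal O(-pm_0)).$$
The map $\phi^*\bar M\to\bar M'$ is generically surjective, so the same bound holds for quotients of $\bar M'$. Since $\deg\bar M'=0$, all subcrystals of $\bar M'$ have degree at most a constant $b$.

**Step 3: the grading is an eigenspace decomposition.** On a chart, consider the operators
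$$\nabla_i=\frac{\gamma_i-1}{\zeta-1}\quad\text{on }M'_{\mathfrak o}[1/p].$$
For $m\in M_{\mathfrak o}$ and $\lambda_i=\mu_i-\mu_0$ we have
$$\nabla_i(x^\mu m)=x^\mu\Big(\frac{\zeta^{\lambda_i}-1}{\zeta-1}\,m+\zeta^{\lambda_i}\Theta_i m\Big),\tag{1}$$
where $\Theta_i$ is the operator of Lemma 3.1 for $M$. By that lemma, $\Theta_i^r\equiv0$ modulo $\varpi$.

Since $\bar M'$ is pure, restriction of $M'/\varpi^j$ to a dense affine open is injective with flat cokernel. So congruences in $M'_{\mathfrak o}$ can be checked on the smooth locus. Formula (1) now shows that $\nabla_i$ preserves $M'_{\mathfrak o}$. It also shows that $(\nabla_i-\lambda_i)^r$ vanishes modulo $(\varpi,\zeta-1)$ on the part of weight $\lambda$.

Consequently, modulo any power of $u$, the projections onto the weight spaces are polynomials in the $\nabla_i$.

**Step 4: descent of subcrystals.** Let $S\subset M'/u^{e+r+1}$ be a subcrystal that is flat outside a negligible set. Remove that set. After removing a further negligible set, we can cover what remains by charts whose pairwise intersections lie in the smooth locus: use just one chart around each generic point of the singular locus.

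The preimage of $S$ in $M'$ is a flat crystal of level $n+1$. By Lemma 3.1, $S_{\mathfrak o}$ is stable under
$$\frac{\gamma_i-1}{\zeta_{n+2}-1}=\frac{\zeta_{n+1}-1}{\zeta_{n+2}-1}\,\nabla_i .$$
The scalar on the right has valuation $p^{-n-1}=v(u^e)$. The quotient by $S$ is flat, so we may cancel $u^e$ at the cost of that much precision. Thus $S'=S/u^{r+1}$ becomes stable under every $\nabla_i$ after extension to $\mathfrak o$. By Step 3 and faithful flatness, $S'$ is graded.

Let $S_0\subset M/u^{r+1}$ be its weight-zero part, and put
$$B=S'/\varpi\subset\bar M',\qquad B_0=S_0/\varpi\subset\bar M .$$
In weight zero, $\nabla_i=\Theta_i$. By Lemma 3.1, $\theta_i$ is a polynomial in $\Theta_i$ modulo $\varpi$. So $B_0$ is a subcrystal on each chart.

On overlaps, $\phi^*$ is exact and faithful, and $\phi^*B_0=B$. These subcrystals therefore glue. Extend $B_0$ over the negligible set by taking all sections of $\bar M$ that restrict into it. Semistability of $M$ gives
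$$\deg B_0\le0 .$$

**Step 5: $\deg B=p\deg B_0$.** By Lemma 4.4, $B$ and $B_0$ have one rank $r'$ on all components. Let $\sigma$ generate $\det B_0$ generically. By Lemma 4.1 it suffices to prove
$$\operatorname{ord}_{\mathfrak p}(\phi^*\sigma)=p\operatorname{ord}_{\mathfrak p}\sigma$$
at each codimension-one point $\mathfrak p$. Here we identify points under Frobenius, which preserves their degrees. The identity holds for rational functions. So we may take $\sigma=b_1\wedge\dots\wedge b_{r'}$, where the $b_j\in S_{0,\mathfrak p}$ reduce to a generic basis of $B_0$.

The $b_j$ define a map $(R_{n+1,\mathfrak p}/u^{r+1})^{r'}\to S'_{\mathfrak p}$ that is injective modulo $\varpi$. Its cokernel $H=\bigoplus_\lambda H_\lambda$ is graded, of finite length, and flat over $\Lambda/u^{r+1}$.

For an $R_{n,\mathfrak p}$-module $N$ of finite length, put
$$l(N)=\operatorname{length}(N/\varpi)=\operatorname{length}N[\varpi].$$
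This does not increase on passing to a subquotient. Flatness gives $l(uH_\lambda)=l(H_\lambda)$. Let $\epsilon_i$ be the weight of $x_i$. Multiplication by $u$ factors as
$$H_\lambda\xrightarrow{\ x_i\ }H_{\lambda+\epsilon_i}\xrightarrow{\ u/x_i\ }H_\lambda .$$
So $l(H_\lambda)\le l(H_{\lambda+\epsilon_i})$ for all $\lambda$ and $i$. All these numbers are therefore equal, and $l(H)=p^d\,l(H_0)$.

The residue extension at $\mathfrak p$ has degree $p^{d-1}$. Hence $H/\varpi$ has length $p\,l(H_0)$ over $R_{n+1,\mathfrak p}$. This is the required identity.

Steps 4 and 5 give $\deg S\le0$. So $M'$ is not destabilized modulo $u^{e+r+1}$. Lemma 4.3, together with Steps 1 and 2, finishes the proof. ∎

## 6. From semistable crystals to good lattices

The next lemma is a piece of the theory of the field of norms.

**Lemma 6.1.** *Let $K'/K$ be finite, let $\Lambda_n$ be the ring of integers of $K'(\pi_n)$, and fix $N$. For large $n$, the subalgebra $\Lambda_n/\pi_n^N\subset\mathfrak o^\flat/u^N$ is independent of $n$.*

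*Proof.* Let $\delta_n$ be the valuation of the different of $K'(\pi_n)/K(\pi_n)$. This sequence is nonincreasing, so it converges. For large $n$, the extension $\Lambda_{n+1}/\Lambda_n$ has degree $p$, and its different has valuation at least $1+\delta_{n+1}-\delta_n\ge3/4$. So it is totally ramified.

Let $T^p+\sum_{i<p}a_iT^i$ be the Eisenstein polynomial of a uniformizer. The terms of its derivative at that uniformizer have distinct valuations. Hence, for large $n$, we have $v(a_i)\ge1/2$ for $0<i<p$. The $p$-th power map therefore takes $\Lambda_{n+1}$ onto $\Lambda_n$ modulo $p^{1/2}\mathfrak o$. This proves the claim once $\pi_n^N\mid p^{1/2}$. ∎

**Theorem 6.2.** *Let $M$ be a locally free crystal of level $0$ and rank $r$, such that all $\phi^{n*}M$ are balanced. Let $M_0$ be a semistable modification of $M$. Then $V(M)$ has a good lattice $L'$ with*
$$pL(M_0)\subset L'\subset p^{-c}L(M_0),$$
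*where $c$ is the constant of Proposition 5.1.*

*Proof.* Let $M$ be defined over $\mathcal O_{K'}$, and take $\Lambda_n$ as in Lemma 6.1. Proposition 5.1 inductively gives semistable crystals $M_n$ of level $n$ over $\Lambda_n$, with $\pi_{n+1}^c$-isogenies $\phi^*M_n\to M_{n+1}$. Its hypothesis holds because $(\phi^*M_n)^{**}$ is a modification of $\phi^{(n+1)*}M$.

Put $\mathcal F_n=\mathcal F(M_n)$ and $L_n=L(M_n)$. Since $\sum_{j>n}p^{-j}\le p^{-n}$, (F1) gives $\pi_n^c$-isogenies $\mathcal F_n\to\mathcal F_m$ for all $m>n$. In particular, inside $V(M)$,
$$\pi_n^cL_m\subset L_n\subset L_m .\tag{2}$$

Put $N=5c+2$. By Lemmas 6.1 and 4.2(2), there are $m>n$ with $\pi_n^N\mid p$ such that $M_m/u^N\cong M_n/u^N$ over the same subalgebra of $\mathfrak o^\flat/u^N$. Put $Q=p^{m-n}$, and let $\Phi$ be the $Q$-th power map. By (F2),
$$\Phi^*(\mathcal F_m/\pi_m^N)\cong\mathcal F_n/\pi_n^N .\tag{3}$$

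To pass to lattices we must bound the torsion. For a Berkovich point $x$ of $X_C$, consider the torsion in the geometric fibre of $\mathcal F_n$ at $x$. Let $\tau_n(x)$ be the valuation of its annihilator, divided by $v(\pi_n)$.

The function $\tau_n$ is continuous: up to scaling, it is the difference of the valuations of the Fitting ideals $\operatorname{Fitt}_r$ and $\operatorname{Fitt}_{r+1}$. It vanishes over the generic points of $\mathcal X_k$, where $M_n$ is free. The isogeny and (3) give
$$|\tau_n-\tau_m/Q|\le c,\qquad\min(\tau_n,N)=\min(\tau_m,N).$$
So wherever $\tau_n<N$, we have $\tau_m=\tau_n\le2c$. Since $X_C$ is connected, this holds everywhere.

For $j=m,n$, the torsion of $\mathcal F_j$ is therefore killed by $\pi_j^{2c+1}$. It follows that
$$L_j/\pi_j^{3c+1}\cong\pi_j^{2c+1}(\mathcal F_j/\pi_j^N).$$
Now (3) gives $\Phi^*(L_m/\pi_m^{3c+1})\cong L_n/\pi_n^{3c+1}$. By (2), Lemma 2.2 applies with $t=\pi_m$. It yields a good lattice between $\pi_m^{2c}L_m$ and $L_m$. The stated bounds follow from (2) with $n=0$. ∎

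## 7. From v-bundles to crystals

### Twisted Higgs bundles

Let $q:\mathcal Z\to\mathcal X_{\mathfrak o}$ be a morphism of admissible formal schemes. A *twisted Higgs bundle* on $\mathcal Z$ consists of

- vector bundles $\mathcal E_\alpha$ on $q^{-1}U_\alpha$, with Higgs fields $\vartheta$ valued in $q^*\Omega$;
- isomorphisms of Higgs bundles $g_{\alpha\beta}$, with $g_{\alpha\alpha}=1$ and
$$g_{\alpha\beta}g_{\beta\delta}=g_{\alpha\delta}\exp\big(-p^2\langle\vartheta,o_{\alpha\beta\delta}\rangle\big).$$

By (P3), the maps
$$g_{\alpha\beta}\exp\big(p^2\langle\vartheta,w_{\alpha\beta}\rangle\big)\tag{4}$$
satisfy the cocycle condition. As in §3, they define a v-bundle with a lattice on the generic fibre of $\mathcal Z$, compatibly with pullback.

For $\mathcal Z=\mathcal X_{\mathfrak o}$ they define a locally free crystal $P$ over $\mathfrak o$, and $P/p$ is an ordinary vector bundle. If $q^*o$ is a coboundary, we can correct the $w_{\alpha\beta}$ to a cocycle. Twisted Higgs bundles on $\mathcal Z$ then become ordinary ones.

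The following is Faltings' local correspondence [Fa]. We recall the proof.

**Lemma 7.1.** *On one chart, the functor from Higgs bundles $(\mathcal E,\vartheta)$ to locally free $\mathcal O^+$-modules is fully faithful, also after inverting $p$. Its essential image contains every $L$ for which $L/p^{d+4}$ is free.*

*Proof.* The functor gives $\mathcal E\otimes R_\infty$, with $\gamma_i$ acting on $\mathcal E$ by $\exp(p^2\omega\vartheta_i)$. Here $\omega=\iota_0(w(\gamma))$ has valuation $1/(p-1)$.

The ring $R_\infty$ is a completed direct sum of eigenspaces for characters of finite order, and its invariant part is $R\widehat\otimes\mathfrak o$. On any other eigenspace, some $\gamma_i-1$ is multiplication by an element dividing $p$. It remains injective after a perturbation divisible by $p^2$. So equivariant homomorphisms have coefficients in $R\widehat\otimes\mathfrak o$, which proves full faithfulness.

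Let $L/p^{d+4}$ be free. By almost vanishing on $U_\infty$, the module $L$ has a basis there in which the $\gamma_i$ have matrices $B_i\equiv1$ modulo $p^a$, with $a=d+3$. Write $R_\infty=R'\oplus R''$, where $R'$ is the part fixed by $\gamma_1$. Then $(1-\gamma_1)R''\supset pR''$.

Write $B_1=B'+B''$ accordingly, with $B''\equiv0$ modulo $p^j$ and $j\ge a$. Choose $T\equiv0$ modulo $p^{j-1}$ with $T-\gamma_1T=B''$. Then
$$(1+T)^{-1}B_1(1+\gamma_1T)\equiv B'\pmod{p^{j+1}}.$$
Iterating gives a basis in which $B_1$ has entries in $R'$ and all $B_i\equiv1$ modulo $p^{a-1}$. The relations $B_1\gamma_1(B_i)=B_i\gamma_i(B_1)$ and the injectivity above force all $B_i$ to have entries in $R'$.

Repeat with $\gamma_2,\dots,\gamma_d$. We obtain commuting matrices $B_i\equiv1$ modulo $p^3$ over $R\widehat\otimes\mathfrak o$. Put $\vartheta_i=\log(B_i)/(p^2\omega)$. ∎

**Proposition 7.2.** *Every v-bundle on $X_C$ becomes, after an alteration of $X$, isomorphic to $V(P)$ for a twisted Higgs bundle $P$ on a model as in §3.*

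*Proof.* We use two facts about models. First, a finite cover of the generic fibre by quasi-compact opens becomes a Zariski cover on an admissible blow-up [FK]. Its centre contains a power of $p$, so it is defined over a finite extension of $\mathbb Q_p$. Second, every integral proper flat model has a projective strictly semistable alteration over a finite extension [dJ, Thm. 6.5].

Start with a semistable model, with algebraic coordinates. On each $U_\infty$, the bundle $V$ has bases on finitely many rational subsets covering $U_\infty$ [KL, Thm. 3.5.8]. For large $m$, the group $p^m\mathbb Z_p^d$ preserves these subsets and fixes these bases modulo $p^{d+4}$.

Adjoin the functions $x_i^{1/p^m}$ of all charts to the function field, and apply the two facts. On each chart of the new model, $V$ has a lattice that is free modulo $p^{d+4}$. Lemma 7.1 gives Higgs bundles $(\mathcal E_\alpha,\vartheta)$ and gluing maps $g_{\alpha\beta}$, the latter defined after inverting $p$.

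It remains to make the gluing integral. We choose finitely generated $\vartheta$-stable submodules $\mathcal E'_\alpha$ spanning $\mathcal E_\alpha[1/p]$, compatible under the $g_{\alpha\beta}$, one chart at a time. The twisting automorphisms preserve such submodules. So the earlier choices define a subsheaf between $p^j\mathcal E_\alpha$ and $p^{-j}\mathcal E_\alpha$ on an open part of $U_\alpha$. Extend it to a finite type subsheaf on $U_\alpha$, and take the $\vartheta$-stable hull.

The $\mathcal O^+$-spans of the $\mathcal E'_\alpha$ glue under (4) to a global lattice $L\subset V$. By Cramer's rule it has bases on rational subsets covering each $U_\infty$. Repeat the second and third paragraphs with these bases. Now all the local lattices are restrictions of $L$, so the $g_{\alpha\beta}$ are integral. ∎

### Approximation

Fix such a $P$, and write $\bar P$ for the vector bundle $P/\mathfrak m$. An *$N$-approximation* of $P$ is a locally free crystal $M$ of level $0$, over some $\Lambda$, with $M_{\mathfrak o}/p^N\cong P/p^N$.

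**Lemma 7.3.** *There are $N$-approximations for every $N\ge1$.*

*Proof.* Shrink the charts so that $P$ is free on them. Let $\kappa$ be a finite field over which $\bar P$ is defined. Deformations of the crystal $\bar P$ to artinian local $\mathcal O_K$-algebras with residue field $\kappa$ are given by cocycles of matrices. By flatness they satisfy Schlessinger's gluing conditions, and the tangent space is finite by Lemma 4.2(2). So there is a complete noetherian versal deformation ring $\mathcal R$.

Let $\mathfrak o_\kappa\subset\mathfrak o$ be the preimage of $\kappa$. In bases lifting $\kappa$-rational ones, $P$ is defined over $\mathfrak o_\kappa$. Each $\mathfrak o_\kappa/p^j\mathfrak o$ is a filtered union of finite local rings with residue field $\kappa$. By versality, $P$ is induced by a continuous homomorphism $\mathcal R\to\mathfrak o$.

This is a $C$-point of an affinoid in the generic fibre of $\operatorname{Spf}\mathcal R$. The $\overline{\mathbb Q}_p$-points of such an affinoid are dense in its $C$-points. Choose one congruent to the given point modulo $p^N$. ∎

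**Lemma 7.4.** *If $V(P)$ has vanishing rational Chern classes, then $\phi^{n*}M$ is balanced for every approximation $M$ and every $n$.*

*Proof.* Frobenius pullback multiplies $\operatorname{ch}_i$ by $p^i$. Riemann–Roch on the local complete intersection $Y=\mathcal X_{\bar k}$ [Fu, Cor. 18.3.1] gives
$$\chi(\phi^{n*}\bar M(m))=\sum_ip^{ni}\int_Y\operatorname{ch}_i(\bar P)\operatorname{ch}(\mathcal O(m))\operatorname{td}(T^{\rm vir}_Y).$$
These numbers can be computed in $\ell$-adic cohomology after mapping to $H^*(X_C)$. By (C2), the terms with $i>0$ vanish. ∎

**Lemma 7.5.** *Suppose that $V(P)$ is semistable of degree zero on all smooth curves in $X$ defined over $\overline{\mathbb Q}_p$. Then there is an $h$ such that no $h$-approximation of $P$ is destabilized modulo $p^h$.*

*Proof.* Let $\mathcal U$ be a nonempty affine formal open in the space of $(d-1)$-tuples of hyperplanes, parametrizing tuples transversal to all strata. If $d=1$, take $\mathcal U=\operatorname{Spf}\mathfrak o$. Let $\mathcal Z\to\mathcal U$ be the universal curve, with its map $q$ to $\mathcal X_{\mathfrak o}$.

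Since $H^2(\mathcal Z,q^*\mathcal T)=0$, the pullback of $P$ is an ordinary Higgs bundle $(\mathcal E,\vartheta)$. By formal GAGA [FK] it is algebraic over $\mathcal O(\mathcal U)$.

Let $b$ bound the degrees of subsheaves of $\bar P$. Let $\mathcal Q$ be the projective $\mathcal O(\mathcal U)$-scheme of flat quotients of $\mathcal E$ whose kernel is $\vartheta$-stable and has Hilbert polynomial
$$r'\chi(\mathcal O_Z(m))+\delta,\qquad0\le r'\le r,\quad1\le\delta\le b .$$

The scheme $\mathcal Q$ has no $C$-point over a point of $\mathcal U(\overline{\mathbb Z}_p)$. Such a point would give a Higgs subbundle of positive degree on the corresponding curve. Through (4), this defines a v-subbundle of the restriction of $V(P)$. Its degree is the same, by (C1) applied to the family $\lambda\vartheta$ with $|\lambda|\le1$. This contradicts the hypothesis.

So the image of $\mathcal Q[1/p]$ is a proper closed subset of $\operatorname{Spec}\mathcal O(\mathcal U)[1/p]$. Hence $\mathcal O_{\mathcal Q}$ is killed by $p^af$, for some integer $a$ and some $f\in\mathcal O(\mathcal U)$ that is nonzero modulo $\mathfrak m$. Take $h>\max(a+2,r)$.

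Suppose that $S$ destabilizes an $h$-approximation modulo $p^h$, and work where $S$ is flat. The subcrystal $S_{\mathfrak o}\subset P/p^h$ is stable under $p^2\vartheta$, by (P2), and has flat quotient. So its reduction modulo $p^{h-2}$ is stable under $\vartheta$. By (4) and faithful flatness, that reduction is also compatible with the $g_{\alpha\beta}$.

Restrict it to the curve given by a point of $\mathcal U(\overline{\mathbb Z}_p)$ with sufficiently general reduction. We require that $f$ be a unit at the point, that the curve avoid the negligible set, and that the hyperplanes form a regular sequence on the quotient modulo $\mathfrak m$. The restricted quotient is then flat. By Lemma 4.4, its kernel has one of the listed Hilbert polynomials.

We obtain an $\mathfrak o/p^{h-2}$-point of $\mathcal Q$ at which $f$ is a unit. This forces $p^a=0$ in $\mathfrak o/p^{h-2}$, a contradiction. ∎

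## 8. Proofs of the main theorems

### Proof of Theorem C

A representation is semistable on curves [Fa, §5; Xu; HX]. On a finite étale cover it has a lattice that is trivial modulo $p$. So its rational Chern classes vanish by (C2).

Conversely, let $V$ satisfy the two conditions. They are preserved by pullback. A v-bundle that becomes a representation after pullback along a surjection of smooth proper varieties is itself a representation [MaW, Thm. 0.1]. By Proposition 7.2 we may therefore assume that $V=V(P)$.

Take $h$ and $b$ as in the proof of Lemma 7.5, and $c$ as in Proposition 5.1. Put
$$c_0=b^2(rs+1)h,\qquad N=c+c_0+2 .$$
None of these numbers depends on a choice of approximation. Now choose an $N$-approximation $M$.

By Lemmas 7.4, 7.5 and 4.3, $M$ has a semistable modification between $M$ and $p^{-c_0}M$. Apply Theorem 6.2 and multiply by $p^{c+c_0}$. This gives a good lattice $L'$ with
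$$p^{N-1}L(M)\subset L'\subset L(M).$$
Under $L(M)/p^N\cong L(P)/p^N$, it corresponds to a lattice $L''\subset L(P)$ with $L''/p\cong L'/p$. So $L''$ is good, and $V$ is a representation by Lemma 2.1. ∎

### Proof of Theorem A

Let $\mathcal H$ be the category of semistable Higgs bundles with vanishing rational Chern classes. Choose a field isomorphism $C\cong\mathbb C$. By Simpson's theorems [Si, Thm. 2 and Cor. 3.10], $\mathcal H$ is stable under exterior powers and under pullback.

A Higgs bundle with vanishing rational Chern classes therefore lies in $\mathcal H$ exactly when none of its exterior powers receives a nonzero map from a Higgs line bundle of positive degree. Since $\mathbf S$ is a tensor equivalence preserving Chern classes, $\mathbf S(\mathcal H)$ does not depend on the lift or the exponential. We may thus use canonical lifts, for which $\mathbf S$ commutes with pullback.

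A destabilizing subsheaf still destabilizes on a general complete intersection curve, and this curve can be chosen over $\overline{\mathbb Q}_p$. So $\mathcal H$ consists exactly of the Higgs bundles with vanishing rational Chern classes that are semistable on all curves over $\overline{\mathbb Q}_p$. Theorem C now applies. ∎

### Proof of Theorem B

**(1) ⇒ (2).** A numerically flat bundle is semistable on all curves. Its rational Chern classes vanish, by [DPS, Cor. 1.19] applied on a smooth projective modification. Apply Theorem C.

**(2) ⇒ (3).** Let $\nu^*E$ correspond to $\rho:\pi_1(X)\to\mathrm{GL}_r(\mathfrak o)$, and let $\mathsf e$ be the tautological basis on $\widetilde X$. Trivialize $E$ on finitely many affinoids covering $X_C$. In these trivializations, $\mathsf e$ and $\mathsf e^{-1}$ have norm at most $|p|^{-a}$ for some $a$. Let $X'$ be the finite étale cover on which $\rho\equiv1$ modulo $p^{2a+4}$.

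Let $x$ be a Berkovich point of $X'_C$, with completed residue field $\mathscr H(x)$. Evaluate $\mathsf e$ at a geometric point of $\widetilde X$ above $x$. The absolute Galois group of $\mathscr H(x)$ moves this matrix by at most $|p|^{a+4}$. By Ax's theorem [Ax], an element moved by at most $\varepsilon$ lies within $|p|^{-2}\varepsilon$ of the ground field.

Hence $E$ has an analytic basis $\mathsf g$ near $x$ with $\|\mathsf e^{-1}\mathsf g-1\|<|p|$ above $x$. This inequality does not depend on the chosen point of $\widetilde X$, and it persists on a neighbourhood of $x$.

By compactness, $E|_{X'}$ is given on a finite affinoid cover by transition matrices in $1+pM_r(\mathcal O^+)$. On an admissible blow-up of a model, this cover is Zariski and these matrices are regular and congruent to $1$ modulo $p$. The blow-up is defined over $\overline{\mathbb Z}_p$, as in Proposition 7.2. Formal GAGA gives the required vector bundle.

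**(3) ⇒ (1).** By [DW2, Thm. 9.7], a bundle with numerically flat reduction is numerically flat. Numerical flatness descends along proper surjections.

The same argument shows that every object of $\mathcal B^\sharp(X_C)$ is numerically flat. Conversely, (3) implies membership in $\mathcal B^\sharp(X_C)$ by its definition. ∎
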